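\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\vs}{\varsigma}
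\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Loss of derivatives on Carnot groups]{The homogeneous dimension is
asymptotically sharp for wave propagators on Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, to leading order, the worst loss of derivatives in $L^p$ for the
wave equation of a sub-Laplacian on a Carnot group of step $s\geq2$ and
dimension $d$. It equals $sd\,|1/2-1/p|+O(d^{3/4})$. The same holds for
Schr\"odinger groups, Bochner--Riesz means and spectral multipliers. Thus the
homogeneous dimension in the theorem of Christ and Mauceri--Meda is
asymptotically sharp in every step. When the step is not fixed, the worst loss
in $L^1$ has order $d^2$. This growth comes from the action of global Fourier
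integral operators on modulation spaces.
\end{abstract}

\maketitle

\section{Introduction}

Consider a Fourier integral operator (FIO) in $d$ variables,
\[
Af(x)=\int e^{i\Phi(x,\eta)}\sigma(x,\eta)\hat f(\eta)\,d\eta,
\]
with a symbol of order zero and a non-degenerate phase, homogeneous of degree
one in $\eta$. By the theorem of Seeger, Sogge and Stein \cite{SSS}, $A$ loses
locally at most
\begin{equation}\label{sss}
(d-1)\left|\frac12-\frac1p\right|
\end{equation}
derivatives in $L^p$, $1<p<\infty$. The model case is the wave propagator
\cite{Mi,Pe}. Cordero, Nicola and Rodino \cite{CNR} studied what happens when
$x$ is not confined to a compact set. For $\mathbf{SG}$ phases they proved that
the sharp loss on the modulation spaces $M^p$ is $d|1/2-1/p|$, both in
regularity and in decay. They also showed that this loss of decay is already
visible in $L^p$. In these results, and in the global $L^p$ theory of \cite{CR},
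the loss is governed by the number of variables.

In one basic hyperbolic problem global FIOs occur even at a fixed time. This is
the wave equation of a sub-Laplacian. After rescaling, its high frequencies
become long times and large distances, and the FIOs which represent the solution
have to be estimated globally \cite{MM24}. It has long been asked whether the
loss is again governed by the number of variables. In this paper we show that it
is not, and we find the largest possible loss to leading order.

\medskip
{\bf Carnot groups.} A Carnot group $G$ of step $s$ is a simply connected Lie
group whose Lie algebra is a sum of non-zero layers
$\fg=\fg_1\oplus\dots\oplus\fg_s$, with $[\fg_1,\fg_j]=\fg_{j+1}$ and
$\fg_{s+1}=0$. Its topological and homogeneous dimensions are
\[
d=\sum_j\dim\fg_j,\qquad Q=\sum_j j\dim\fg_j\leq sd .
\]
A basis $(X_i)$ of $\fg_1$ defines the sub-Laplacian $L=-\sum_i X_i^2$. For
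$1\leq p\leq\infty$, let $\vs_p=\vs_p(L)$ be the infimum of all $\nu\geq0$ such
that, for every $\chi\in C_0^\infty((0,\infty))$,
\begin{equation}\label{loss}
\|e^{it\sqrt L}\chi(\sqrt L)\|_{L^p\to L^p}\leq C_\chi\, t^{\nu},\qquad t\geq1 .
\end{equation}
By homogeneity, $\vs_p$ is the loss of derivatives for the wave equation at time
one. It is known that
\begin{equation}\label{known}
(d-1)\left|\frac12-\frac1p\right|\leq\vs_p\leq Q\left|\frac12-\frac1p\right|.
\end{equation}
The upper bound follows from the multiplier theorem of Christ \cite{Ch} and
Mauceri--Meda \cite{MaMe}, which requires $Q/2$ derivatives of the multiplier.
The lower bound is due to Martini, M\"uller and Nicolussi Golo \cite{MMNG}.

The evidence has favoured the lower bound. Hebisch \cite{He} and M\"uller--Stein
\cite{MSt1} discovered that on Heisenberg groups $Q/2$ can be replaced by $d/2$.
The wave equation has the Euclidean loss \eqref{sss} on groups of Heisenberg
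type \cite{MSt2,MSe} and, more generally, on M\'etivier groups \cite{MM24}. On
every group of step two the multiplier threshold is smaller than $Q/2$
\cite{MM16}. Recently Han and Yang \cite{HY} proved that it equals $d/2$ on the
Engel group, which has step three. Whether the topological dimension suffices in
general is asked in \cite{Ma,MMNG}; see also the introduction of \cite{MM24}.

We begin with an example showing that no multiple of $d$ suffices.

\begin{theorem}\label{example}
For every $m\geq2$ there is a sub-Laplacian on a Carnot group of dimension
$d=3m+1$ such that $\vs_1\geq\lfloor m^2/4\rfloor$. The supremum of $\vs_1$ over
all Carnot groups of dimension $d$ is comparable to $d^2$ as $d\to\infty$.
\end{theorem}

{\bf Modulation spaces.} The norm of a function in $M^p$ is the $L^p$ norm of
its short-time Fourier transform, that is, of a matrix coefficient of the
Heisenberg group. This is why $M^p$ estimates can be read as $L^p$ estimates on
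nilpotent groups. In Theorem \ref{example} the wave group acts, along a stable
geodesic, as a metaplectic FIO whose canonical transformation is a long Jordan
block. Up to rotations such an operator is a dilation, and dilations are also
behind the loss found in \cite{CNR}. Here the product of the dilation factors
grows like $t^{m^2/2}$, although only $O(m)$ variables are involved.

Our main result goes further, and reaches the upper bound in \eqref{known}.

\begin{theorem}\label{main}
For every $s\geq2$ there is a constant $C_s$ with the following property. For
every $d\geq s+1$ there is a sub-Laplacian on a Carnot group of step $s$ and
dimension $d$ such that
\begin{equation}\label{mainest}
\vs_p\geq sd\left|\frac12-\frac1p\right|-C_s\,d^{3/4},\qquad 1\leq p\leq\infty .
\end{equation}
\end{theorem}

The leading term is sharp, by \eqref{known} and $Q\leq sd$. For these groups
$Q/d\to s$ and $\vs_1/Q\to1/2$ as $d\to\infty$. The result carries over to the
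other classical problems of the functional calculus.

\begin{corollary}\label{cor}
Let $L$ be as in Theorem \ref{main}, $1\leq p\leq\infty$ and $\nu>0$. Each of
the following statements implies $\nu\geq sd|1/2-1/p|-C_sd^{3/4}-2$.
\begin{itemize}
\item[(a)] $(1+L)^{-\nu/2}\cos\sqrt L$ is bounded on $L^p$.
\item[(b)] $(1+L)^{-\nu}e^{iL}$ is bounded on $L^p$.
\item[(c)] $(1-L)_+^{\nu}$ is bounded on $L^p$.
\item[(d)] $\|F(\sqrt L)\|_{L^p\to L^p}\lesssim\|F\|_{C^\nu}$ for smooth $F$
supported in any fixed compact subset of $(0,\infty)$.
\end{itemize}
\end{corollary}

On every Carnot group all four statements hold for $\nu>Q|1/2-1/p|$, by
\cite{Ch,MaMe} and interpolation; see \cite{BDN} for (b) in greater generality.
Hence none of these theorems remains true, in any given step, with $Q$ replaced
by $(1-\varepsilon)Q$. To our knowledge, no published lower bound for the wave
equation on a Carnot group improves on \eqref{known}. We do not determine
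$\vs_p$ for the individual groups, and we do not claim that the error term in
\eqref{mainest} is optimal.

Let us describe the proof of Theorem \ref{main}. Almost all the dimension of our
groups lies in the last layer, whose dual variable is essentially a Hermitian
matrix $\mu$. In suitable representations $L$ is a perturbation of an oscillator
of Pais--Uhlenbeck type \cite{PU}, which is stable but has indefinite energy.
When one of its frequencies is as small as $h$, the corresponding mode can hold
$h^{1-s}$ quanta while $L$ stays almost unchanged. The propagator therefore
contains a factor $e^{iT\Omega(\mu)}$ with $|\nabla\Omega|\asymp h^{1-s}$. For
$T$ slightly larger than $1/h$ this factor moves mass to distance about $T^s$ in
the last layer, which is as far as it can go. Invariance under conjugation of
$\mu$ then forces the mass to spread over a large orbit. The resulting growth of
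an $\mathcal FL^1$ norm is a phenomenon of Beurling--Helson type, as are the
counterexamples in \cite{CNR}. Two classical ideas enter: quasimodes along a
stable orbit, as in \cite{Ra}, and decay of invariant functions, as in the
radial lemma of Strauss \cite{St}.

\medskip
The plan is as follows. Section \ref{sec2} collects the tools from
time-frequency analysis. In Section \ref{sec3} we recall the functional calculus
of $L$, and we construct the groups and their representations. Approximate
eigenfunctions are built in Section \ref{sec4}. Section \ref{sec5} proves
Theorem \ref{main} for $p=1$. Section \ref{sec6} contains the passage to general
$p$ and the proofs of Corollary \ref{cor} and Theorem \ref{example}.

\medskip
\textbf{Notation.} $\Herm(n)$ is the space of Hermitian $n\times n$ matrices,
with the pairing $\tr(\mu y)$. The symbol $\zeta^*$ denotes the conjugate
transpose. The compression of a matrix $y$ to a subspace $\cY$ is written
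$y_\cY$. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ never depend on the
large parameter $\lambda$, nor on the point of the group.

\section{Preliminary results on time-frequency methods}\label{sec2}

\subsection{Metaplectic operators}
Let $\cI$ be a finite set and $\cH=L^2(\R^{\cI})$. Let $A_\alpha$,
$\alpha\in\cI$, be the annihilation operators and $\phi_\bn$,
$\bn\in\mathbb N^{\cI}$, the Hermite basis. Thus
$A_\alpha\phi_\bn=\sqrt{n_\alpha}\,\phi_{\bn-e_\alpha}$. Given signs
$\sigma_\alpha=\pm1$, put $\sJ=\diag(\sigma_\alpha)$ and
\[
Z_\alpha=A_\alpha\ \text{ if }\sigma_\alpha=1,\qquad
Z_\alpha=A_\alpha^*\ \text{ if }\sigma_\alpha=-1 .
\]
Then $[Z_\alpha,Z_{\alpha'}^*]=\sJ_{\alpha\alpha'}$ and
$[Z_\alpha,Z_{\alpha'}]=0$. In both cases $Z_\alpha$ lowers
$\sigma_\alpha n_\alpha$ by one. For $\zeta\in\C^{\cI}$ and a Hermitian matrix
$\sH$ define
\[
\zeta^w=\sum_\alpha(\bar\zeta_\alpha Z_\alpha+\zeta_\alpha Z_\alpha^*),\qquad
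\sH^w=\frac12\sum_{\alpha,\alpha'}\sH_{\alpha\alpha'}
(Z_\alpha^*Z_{\alpha'}+Z_{\alpha'}Z_\alpha^*).
\]
These are the Weyl quantizations of a real linear form and of a real quadratic
form, and the operators $e^{i\zeta^w}$ are the time-frequency shifts. The
commutation relations give
\begin{equation}\label{comm}
\begin{gathered}
{}[\zeta_1^w,\zeta_2^w]=2i\im(\zeta_1^*\sJ\zeta_2),\qquad
i[\sH^w,\zeta^w]=(i\sH\sJ\zeta)^w,\\
(\zeta^w)^2+((i\zeta)^w)^2=4(\zeta\zeta^*)^w .
\end{gathered}
\end{equation}
We use the following standard facts \cite[Chapter 4]{Fo}. Let $\sH(t)$ be a
smooth family of Hermitian matrices, and solve
\[
S'=i\sH\sJ S,\quad S(0)=I,\qquad\qquad W'=i\sH^wW,\quad W(0)=I .
\]
Then $S^*\sJ S=\sJ$. The operator $W(t)$ is metaplectic with symplectic map
$S(t)$. It is unitary, it acts smoothly in $t$ on the Schwartz space, and\begin{equation}\label{cov}
W\zeta^wW^{-1}=(S\zeta)^w,\qquad W\sM^wW^{-1}=(S\sM S^*)^w
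\end{equation}
for every vector $\zeta$ and every Hermitian matrix $\sM$.

The next lemma is a special case of the $M^1\to M^\infty$ estimate of Cauli,
Nicola and Tabacco \cite{CNT}. We recall its short proof.

\begin{lemma}\label{disp}
Let $W$ be a metaplectic operator. Let $\Lambda$ be the product of the singular
values $\geq1$ of its symplectic map, regarded as a real linear map. If
$\psi_1,\psi_2$ are linear combinations of Hermite functions of degree at most
$N$, then
\[
\sup_\zeta|\la e^{i\zeta^w}W\psi_1,\psi_2\ra|\leq
C_N\Lambda^{-1/2}\|\psi_1\|\,\|\psi_2\| .
\]
\end{lemma}

\begin{proof}
By the Euler decomposition of a symplectic matrix, $W=W_1W_0W_2$. Here $W_1,W_2$
correspond to orthogonal symplectic maps, and
$W_0f=\Lambda^{-1/2}f(D^{-1}\cdot)$ with $D$ diagonal and $\det D=\Lambda$. The
operators $W_1,W_2$ preserve the finite-dimensional space in question, and
$W_1^{-1}e^{i\zeta^w}W_1$ is again a time-frequency shift. So the left-hand side
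is at most $\Lambda^{-1/2}\|W_2\psi_1\|_{L^\infty}\|W_1^{-1}\psi_2\|_{L^1}$.
\end{proof}

\subsection{Fourier transforms of invariant functions}
For a subspace $\cY\subset\C^n$, let $U(\cY)$ be the group of unitary matrices
which act as the identity on $\cY^\perp$.

\begin{lemma}\label{strauss}
Let $\cY\subset\C^n$ have codimension $q$, with $n>2q+1$, and set
$\Delta=(n-q)(n-2q-1)$. Let $b\in L^2(\Herm(n))$ be supported in the unit ball
and invariant under conjugation by $U(\cY)$. Let $y,y^0\in\Herm(n)$ and
$R\geq1$. Suppose that the $n$ eigenvalues of $y^0$ are at mutual distance at
least $R$, and that $\|(y-y^0)_\cY\|\leq R/4$. Then
\[
\Big|\int e^{i\tr(\mu y)}b(\mu)\,d\mu\Big|\leq C_nR^{-\Delta/2}\|b\|_{L^2}.
\]
\end{lemma}

\begin{proof}
By invariance we may replace $e^{i\tr(\mu y)}$ by its average
\[
\int_{U(\cY)}e^{i\tr(\mu\,uyu^{-1})}\,du .
\]
Choose a non-negative Schwartz function $\vartheta$ which is at least $1$ on the
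unit ball and has a compactly supported Fourier transform. By the
Cauchy--Schwarz inequality, the square of the integral is at most
\[
\|b\|_{L^2}^2\iint|\hat\vartheta(uyu^{-1}-u'yu'^{-1})|\,du\,du'
\lesssim\|b\|_{L^2}^2\,|\Sigma|,
\]
where $\Sigma=\{u\in U(\cY):\|[u,y_\cY]\|\leq C\}$ and $|\Sigma|$ is its Haar
measure.

Let $y_1\leq\dots\leq y_{n-q}$ be the eigenvalues of $y_\cY$, and let
$y^0_1<\dots<y^0_n$ be those of $y^0$. The min-max principle gives
$y^0_a-R/4\leq y_a\leq y^0_{a+q}+R/4$. Hence $y_{a+q+1}-y_a\geq R/2$. Cut the
list $(y_a)$ at every gap of length at least $R/(2n)$. Each resulting group has
at most $q+1$ elements.

In an eigenbasis of $y_\cY$, every $u\in\Sigma$ satisfies
$|u_{aa'}|\,|y_a-y_{a'}|\leq C$. Thus $u_{aa'}=O(1/R)$ when $a$ and $a'$ belong
to different groups. By the polar decomposition, $u$ is within $O(1/R)$ of the
subgroup of block diagonal unitary matrices. This subgroup has dimension at most
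$(q+1)(n-q)$, hence codimension at least $\Delta$. Up to conjugation there are
finitely many such subgroups. Therefore $|\Sigma|\lesssim R^{-\Delta}$.
\end{proof}

\section{Preliminary results on Carnot groups}\label{sec3}

\subsection{Spectral multipliers}
We shall need three known facts. Below, $|g|$ is a homogeneous norm on $G$.

\begin{theorem}\label{calculus}
Let $F\in C_0^\infty((0,\infty))$.
\begin{itemize}
\item[(i)] {\rm(\cite{Hu})} $F(L)f=f*K$ for a Schwartz function $K$, with
$K(g^{-1})=K(g)$. In particular $\|F(L)\|_{L^1\to L^1}=\|K\|_{L^1}$.
\item[(ii)] {\rm(\cite{Ch,MaMe})} If $\nu'>\nu\geq0$, then
$\|(1+|\cdot|)^\nu K\|_{L^2}\lesssim\|F\|_{H^{\nu'}}$, uniformly for $F$
supported in a fixed compact subset of $(0,\infty)$.
\item[(iii)] {\rm(\cite{NS,LM})} For every unitary representation $\pi$ of $G$,
the operator $d\pi(L)$ is essentially self-adjoint on the smooth vectors, and
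$\pi(K):=\int K(g)\pi(g)\,dg=F(d\pi(L))$.
\end{itemize}
\end{theorem}

By homogeneity, $F(L)$ and $F(cL)$ have the same norm on $L^p$ for every $c>0$.

\subsection{The groups}
Fix $s\geq2$ and $n,r\geq1$, and put $m=s-1$. Let
\[
\fv=\fv_0\oplus\dots\oplus\fv_{m-1},\qquad \fv_l=\C^{n\times r},
\]
with the standard Hermitian product. Let $\sS v=(0,v_0,\dots,v_{m-2})$ be the
shift on $\fv$. Let $\mathcal B$ be the real vector space of the block operators
$\sB=(B_{l+l'})_{0\leq l,l'<m}$ on $\fv$ such that
\begin{equation}\label{B}
\begin{gathered}
B_l=b_lI\quad(l<m-1),\qquad B_l=0\quad(l\geq m),\\
B_{m-1}v_0=\mu v_0-\tau v_0\diag(1,\dots,r),
\end{gathered}
\end{equation}
with $b_l,\tau\in\R$ and $\mu\in\Herm(n)$. Every such $\sB$ is Hermitian and
satisfies
\begin{equation}\label{hankel}
\sB\sS=\sS^*\sB .
\end{equation}
Let $\fz=\fz_0\oplus\dots\oplus\fz_{m-1}$ be the dual space of $\mathcal B$,
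where $\fz_l$ is dual to the component $B_l$. On $\fg=\R X\oplus\fv\oplus\fz$
declare $\fz$ to be central, and set
\[
[X,v]=i\sS v,\qquad [v,v']\in\fz,\qquad \la\sB,[v,v']\ra=-\im(v^*\sB v').
\]
The only non-trivial case of the Jacobi identity is
$[i\sS v,v']+[v,i\sS v']=0$, which follows from \eqref{hankel}. Moreover
$[X,\fv_l]=\fv_{l+1}$ and $[\fv_0,\fv_l]=\fz_l$, with $\fv_m=0$. Hence $\fg$ is
stratified of step $s$, with layers
\[
\fg_1=\R X\oplus\fv_0,\qquad \fg_j=\fv_{j-1}\oplus\fz_{j-2}\quad(2\leq j\leq s).
\]
We call the corresponding group $G_{s,n,r}$. Its sub-Laplacian $L$ is defined by
$X$ and a real orthonormal basis of $\fv_0$. Its dimension is
\begin{equation}\label{dim}
d=n^2+2mnr+m+1\ \text{ if } r\geq2,\qquad d=3m+1\ \text{ if } n=r=1 .
\end{equation}
We write its elements as $g=\exp(v+z)\exp(xX)$.

\subsection{The representations}
Let $\rho_0=0$, and fix real numbers $\rho_1,\dots,\rho_{m-1}$ which are
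linearly independent over $\mathbb Q$. From now on $b_0,\dots,b_{m-2}$ are
defined by
\[
P(\omega):=\prod_{k=0}^{m-1}(\omega-\rho_k)
=\omega^m-\sum_{l<m-1}b_l\,\omega^{m-1-l}.
\]
For small real $c$, the equation $P(\omega)=c$ has simple real roots
$\omega_k(c)$. They are analytic in $c$, and $\omega_k(0)=\rho_k$. Put
\begin{equation}\label{gamma}
\gamma_k(c)=\frac{\omega_k(c)^m}{P'(\omega_k(c))}.
\end{equation}
For $k\geq1$ this is a non-vanishing analytic function, while $\gamma_0(c)$ is
$c^m$ times such a function. Write $b_{m-1}=c$, and define monic polynomials by
$P_0=1$ and $P_{l+1}=\omega P_l-b_l$. Then $P_m=P-c$, and
\begin{equation}\label{residue}
\sum_k\gamma_k(c)P_l(\omega_k(c))=b_l,\qquad 0\leq l<m .
\end{equation}
Indeed, the left-hand side is the sum of the residues of $\omega^mP_l/P_m$.
Since $\omega^{m-l}P_l=P_m+\sum_{i=l}^{m-1}b_i\omega^{m-1-i}$, this function
equals $\omega^l+b_l\omega^{-1}+O(\omega^{-2})$ at infinity.

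Let $\lambda$ be large, and take $\tau=1/\lambda$ in \eqref{B}. Write
$\mu=\sU\diag(\theta_1,\dots,\theta_n)\sU^{-1}$ with $\sU$ unitary. For
$\beta=(a,j)$ let $e_\beta\in\C^{n\times r}$ be the corresponding matrix unit.
Then $\sU e_\beta$ is an eigenvector of $B_{m-1}$ with eigenvalue
\[
c_\beta=\theta_a-j/\lambda .
\]
Assume that all the $c_\beta$ are small and non-zero. Let $\cI$ be the set of
pairs $\alpha=(\beta,k)$, $0\leq k<m$, and put
\[
\omega_\alpha=\omega_k(c_\beta),\qquad
\sigma_\alpha=\operatorname{sgn}\gamma_k(c_\beta),\qquad
D_\alpha=|\gamma_k(c_\beta)|^{1/2}.
\]
Define $\sR,\sT:\fv\to\C^{\cI}$ by
\begin{equation}\label{T}
(\sR v)_{\beta,k}=\sum_{l=0}^{m-1}P_l(\omega_{\beta,k})(\sU^{-1}v_l)_\beta,
\qquad \sT=\diag(D_\alpha)\,\sR .
\end{equation}
The matrix $(P_l(\rho_k))_{0\leq k,l<m}$ has a non-zero Vandermonde determinant,
so $\sR$ and $\sR^{-1}$ are uniformly bounded. Let $\zeta_\beta\in\C^{\cI}$ have
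entries $D_{\beta,k}$ in the block $\beta$ and zero elsewhere, and set
\[
\Gamma=\sum_\beta\zeta_\beta\zeta_\beta^*,\qquad
\sM=\diag(\sigma_\alpha\omega_\alpha)-\Gamma .
\]

\begin{proposition}\label{rep}
We have
\begin{equation}\label{inter}
\sM\sJ\sT=\sT\sS,\qquad \sT^*\sJ\sT=\sB .
\end{equation}
For every $\eta\in\R$, the formula
\begin{equation}\label{pi}
\pi(g)=e^{i\lambda\la\sB,z\ra+ix\eta}\;
e^{i\sqrt{\lambda/2}\,(\sT v)^w}e^{ix\sM^w}
\end{equation}
defines a unitary representation of $G_{s,n,r}$ on $\cH$, and
\begin{equation}\label{dpi}
d\pi(L)=(\eta+\sM^w)^2+2\lambda\Gamma^w .
\end{equation}
\end{proposition}

\begin{proof}
The identities \eqref{inter} can be checked in each block $\beta$ separately.
The image under $\sT$ of $\sU e_\beta\in\fv_l$ is
$\zeta^l=(D_{\beta,k}P_l(\omega_{\beta,k}))_k$. In particular
$\zeta^0=\zeta_\beta$, and the same formula gives $\zeta^m=0$. By
\eqref{residue}, $\zeta_\beta^*\sJ\zeta^l=b_l$ for $l<m$, where
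$b_{m-1}=c_\beta$. Hence
\[
\sM\sJ\zeta^l=\diag(\omega_\alpha)\zeta^l-b_l\zeta_\beta=\zeta^{l+1},
\]
which is the first identity. Since $\sM$ is Hermitian, it follows that
$(\zeta^l)^*\sJ\zeta^{l'}=\zeta_\beta^*\sJ(\sM\sJ)^{l+l'}\zeta_\beta$. This
equals $b_{l+l'}$ if $l+l'<m$, and it vanishes otherwise. This is the second
identity.

By \eqref{comm} and \eqref{inter}, the operators $i\sqrt{\lambda/2}\,(\sT v)^w$
have commutators $i\lambda\la\sB,[v,v']\ra$. So the Weyl relations give a
representation of $\exp(\fv\oplus\fz)$. By \eqref{cov} and \eqref{inter},
conjugation by $e^{ix\sM^w}$ replaces $v$ by $e^{ix\sS}v$. Thus \eqref{pi} is a
representation of the semidirect product. Finally, compute $L$ with the real
orthonormal basis $\sU e_\beta$, $i\sU e_\beta$ of $\fv_0$. The last identity in
\eqref{comm} gives \eqref{dpi}.
\end{proof}

\section{Approximate eigenfunctions}\label{sec4}

Fix an integer $\kappa\geq2$, on which constants may depend. Fix
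$\chi\in C_0^\infty((0,\infty))$ with $\chi(1)=1$. Put
\[
h=\lambda^{-\kappa},\qquad T=\lambda/h,
\]
and let $K$ be the kernel of $e^{iT\sqrt L}\chi(\sqrt L/\lambda)$. By
homogeneity,
\begin{equation}\label{scale}
\|K\|_{L^1}=\|e^{it\sqrt L}\chi(\sqrt L)\|_{L^1\to L^1},\qquad
t=\lambda^{\kappa+2}.
\end{equation}
In this section $\theta$ ranges over a box on which
\begin{equation}\label{hyp1}
h\leq|c_\beta|\lesssim1/\lambda\qquad\text{for all }\beta .
\end{equation}
The signs $\sigma_\alpha$ are then constant on the box, and $\sigma_{\beta,k}$
does not depend on $\beta$ when $k\geq1$. We also fix $\bI\in\mathbb N^{\cI}$,
depending on $\lambda$ but not on $\theta$, such that
\begin{equation}\label{hyp2}
I_{\beta,k}=0\ \text{ for }k\geq1,\qquad D_\alpha^2I_\alpha\lesssim1\
\text{ for all }\alpha .
\end{equation}

Let $\xi\in[0,1]$. We call $f(\theta,\xi)$ a \emph{symbol} if
$|\nabla_\theta^j\partial_\xi^{j'}f|\leq C_{j,j'}h^{-j}$ for all $j,j'$. By
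\eqref{gamma}, \eqref{hyp1} and \eqref{hyp2}, the functions
\begin{equation}\label{symbols}
D_\alpha\sqrt{I_\alpha+1},\qquad h\nabla_\theta\log D_\alpha,\qquad
h^mD_\alpha^{-2}
\end{equation}
are symbols. We call a vector \emph{admissible} if it is a finite sum
$\sum f_\bn\phi_\bn$, where $|\bn-\bI|\lesssim1$ and the $f_\bn$ are symbols.
Admissible vectors have bounded norm. The operators $D_\alpha Z_\alpha$ and
$D_\alpha Z_\alpha^*$ preserve admissibility, and hence so does $\Gamma^w$.

Let $\cH_\bI$ be the span of the $\phi_\bn$ such that
\begin{equation}\label{charge}
\sum_k\sigma_{\beta,k}(n_{\beta,k}-I_{\beta,k})=0\qquad\text{for every }\beta .
\end{equation}
This space is invariant under $\Gamma^w$. Finally, put
\[
\Omega(\theta)=\sum_\alpha\sigma_\alpha\omega_\alpha\big(I_\alpha+\tfrac12\big),
\]
and take $\eta=\lambda+\xi-\Omega(\theta)$ in \eqref{pi}.

\begin{proposition}\label{quasi}
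For large $\lambda$ there are an admissible vector
$\psi(\theta,\xi)\in\cH_\bI$ and a real symbol $e(\theta,\xi)$ such that
\[
\la\pi(K)\psi,\psi\ra=e^{iT(\lambda+\xi)+ie/h}+O(1/\lambda).
\]
\end{proposition}

\begin{proof}
Let $\cQ=\sum_\alpha\sigma_\alpha\omega_\alpha(A_\alpha^*A_\alpha-I_\alpha)$.
Then $\sM^w=\Omega+\cQ-\Gamma^w$, and \eqref{dpi} becomes
\[
d\pi(L)=\lambda^2+2\lambda\xi+2\lambda(\cQ+\lambda^{-1}\mathcal P),\qquad
\mathcal P=\tfrac12(\xi+\cQ-\Gamma^w)^2 .
\]
Call $\sum_\beta\sum_{k\geq1}n_{\beta,k}$ the level of $\phi_\bn\in\cH_\bI$. By
\eqref{charge}, $|\bn-\bI|$ is bounded by a multiple of the level, and
$\phi_\bI$ is the only basis vector of level zero. The operator $\mathcal P$
preserves admissibility, has real matrix entries, and raises the level by at
most $4$.

Again by \eqref{charge}, the eigenvalue of $\cQ$ on $\phi_\bn$ is
\[
\sum_\beta\sum_{k\geq1}\sigma_{\beta,k}(\omega_{\beta,k}-\omega_{\beta,0})
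n_{\beta,k}.
\]
On bounded levels this differs by $O(1/\lambda)$ from
$\sum_{k\geq1}\pm\rho_k\sum_\beta n_{\beta,k}$, with signs depending only on
$k$. Let $N=\kappa+1$. The $\rho_k$ are rationally independent. So, for large
$\lambda$, the eigenvalues of $\cQ$ on the levels $1,\dots,4N$ stay away from
zero, and their reciprocals are symbols.

We can therefore run the Rayleigh--Schr\"odinger recursion. Put
$\psi_0=\phi_\bI$ and, for $1\leq j\leq N$,
\[
e_j=\la\mathcal P\psi_{j-1},\psi_0\ra,\qquad
\psi_j=\cQ^{-1}\Big(\sum_{i=1}^je_i\psi_{j-i}-\mathcal P\psi_{j-1}\Big)
\perp\psi_0 .
\]
By induction the vector in parentheses is orthogonal to $\psi_0$ and has level
at most $4j$. Moreover $e_j$ is a real symbol and $\psi_j$ is admissible. Set
\[
\psi=\sum_{j=0}^N\lambda^{-j}\psi_j,\qquad
\mathcal E=\lambda^2+2\lambda\xi+2\sum_{j=1}^N\lambda^{1-j}e_j .
\]
Then $\|\psi\|=1+O(1/\lambda)$ and
$\|(d\pi(L)-\mathcal E)\psi\|\lesssim\lambda^{-N}$. Since
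$\mathcal E-(\lambda+\xi)^2$ is a symbol, we have
$\sqrt{\mathcal E}=\lambda+\xi+e/\lambda$ for a real symbol $e$.

The function $F(y)=e^{iT\sqrt y}\chi(\sqrt y/\lambda)$ has Lipschitz constant
$O(\lambda^\kappa)$. By Theorem \ref{calculus} (iii) and the spectral theorem,
$\|\pi(K)\psi-F(\mathcal E)\psi\|\lesssim\lambda^{\kappa-N}=1/\lambda$. It
remains to note that $\chi(\sqrt{\mathcal E}/\lambda)=1+O(1/\lambda)$.
\end{proof}

We now define the test functions. Put
\[
\Phi_{\mu,\xi}(v,x)=\big\la e^{i\sqrt{\lambda/2}\,(\sT v)^w}e^{ix\sM^w}\psi,
\psi\big\ra .
\]
This does not depend on the choice of $\sU$, provided that the $\theta_a$ are
distinct and listed in increasing order. Indeed, replacing $\sU$ by
$\sU\diag(e^{it_a})$ multiplies $(\sT v)_{(a,j),k}$ by $e^{-it_a}$. By
\eqref{cov}, this amounts to conjugation by
$\exp(-i\sum_\alpha t_a\sigma_\alpha A_\alpha^*A_\alpha)$, where
$\alpha=((a,j),k)$. That operator commutes with $\sM^w$, and it acts on
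$\cH_\bI$ as a scalar. Consequently
\begin{equation}\label{equiv}
\Phi_{u\mu u^{-1},\xi}(v,x)=\Phi_{\mu,\xi}(u^{-1}v,x)\qquad
\text{for all unitary }u .
\end{equation}

Fix $\varphi\in C_0^\infty((0,1/2))$ with $\varphi\geq0$ and $\int\varphi=1$,
and set
\[
f_\mu(g)=\int\varphi(\xi)e^{-iT(\lambda+\xi)-ie/h}\la\pi(g)\psi,\psi\ra\,d\xi .
\]
Proposition \ref{quasi} gives
\begin{equation}\label{pair}
\int_GK(g)f_\mu(g)\,dg=1+O(1/\lambda).
\end{equation}
On the other hand, by \eqref{pi},
\begin{equation}\label{fmu}
f_\mu(g)=e^{i\lambda\la\sB,z\ra-ix\Omega(\theta)}
\int e^{i(x-T)(\lambda+\xi)}\varphi(\xi)e^{-ie/h}\Phi_{\mu,\xi}(v,x)\,d\xi .
\end{equation}
The function $\Phi$ depends on $\xi$ only through $\psi$. So each
$\xi$-derivative of the amplitude in \eqref{fmu} costs $O(1/h)=O(T/\lambda)$.
Integrating by parts, we get for every $N$
\begin{equation}\label{xloc}
|f_\mu(g)|\lesssim\lambda^{-N}\qquad\text{if }|x-T|\geq T/2 .
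\end{equation}

\section{Proof of Theorem \ref{main} for $p=1$}\label{sec5}

Let $r\geq2m+1$, $n=r^2$ and $q=mr$, so that $n>2q+1$. We shall prove that on
$G_{s,n,r}$
\begin{equation}\label{goal}
\vs_1\geq\tfrac12(s\Delta-r^3),\qquad \Delta=(n-q)(n-2q-1).
\end{equation}

\subsection{Choice of the parameters}
For $1\leq a\leq n$ let $j(a)=\lceil a/r\rceil$. Let $\cO$ be the set of
$\mu\in\Herm(n)$ whose eigenvalues, in increasing order, satisfy
\[
ah<\theta_a-j(a)/\lambda<(a+\tfrac12)h,\qquad 1\leq a\leq n .
\]
The eigenvalues thus form $r$ clusters of $r$ elements each. Distances are at
least $h/2$ within a cluster, and at least $1/(2\lambda)$ between clusters. Put
\[
I_{(a,j(a)),0}=\lceil ah^{-m}\rceil,\qquad I_\alpha=0\ \text{ for all other }
\alpha .
\]
We have $c_{a,j(a)}\asymp h$, and $|c_{a,j}|\asymp1/\lambda$ for $j\neq j(a)$.
So \eqref{hyp1} and \eqref{hyp2} hold.

Let $\mu_0\in\cO$. The Riesz projections of $\mu$ are holomorphic and bounded on
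a complex ball of radius $ch$ about $\mu_0$. By Cauchy's estimates, $\sU$ can be
chosen near $\mu_0$ so that
\begin{equation}\label{eigen}
|\nabla_\mu^j\sU|\lesssim h^{-j},\qquad
|\nabla_\mu^j\theta|\lesssim h^{1-j},\qquad j\geq1 .
\end{equation}
From now on, symbols are understood as functions of $\mu$ in place of $\theta$.
By \eqref{eigen}, the symbols of Section \ref{sec4} remain symbols. The entries
of $\sR$ and $\sR^{-1}$ are symbols too.

Regard $\Omega$ as a function of $\mu$. Its $\theta$-derivatives of positive
order are $O(h^{-m})$. Hence
\begin{equation}\label{Omega}
|\nabla_\mu^j\Omega|\lesssim h^{-m+1-j},\qquad j\geq1 .
\end{equation}
Moreover $\nabla_\mu\Omega=\sU\diag(\partial_{\theta_a}\Omega)\sU^{-1}$. Since
$\omega_0'(0)=1/P'(0)$,
\[
\partial_{\theta_a}\Omega=\pm\frac{a\,h^{-m}}{P'(0)}\,(1+O(h)).
\]
The sign is that of $\gamma_0(c)$ for small $c>0$, and it does not depend on
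$a$. Recall that $Th^{-m}=\lambda h^{-s}$. It follows that, for $x\geq T/2$ and
$\mu\in\cO$, the eigenvalues of $x\nabla\Omega(\mu)$ are at mutual distance at
least
\begin{equation}\label{R}
R:=c_0\lambda h^{-s},
\end{equation}
for some constant $c_0>0$.

Define the weight and the test function
\[
\varrho(\mu)=\prod_{a=1}^n\varphi\Big(\frac{\theta_a-j(a)/\lambda}{h}-a\Big),
\qquad f=\int\varrho(\mu)f_\mu\,d\mu .
\]
The weight is a symbol, it is supported in $\cO$, and it is invariant under
conjugation. Let $V=\int\varrho\,d\mu$. In Weyl's integration formula the
density is $\prod_{a<a'}(\theta_a-\theta_{a'})^2$, so
\begin{equation}\label{V}
V\gtrsim h^{n}\,h^{r^2(r-1)}\lambda^{-n^2}=h^{r^3}\lambda^{-n^2}.
\end{equation}
By \eqref{pair},
\begin{equation}\label{dual}
V\lesssim\|K\|_{L^1}\|f\|_{L^\infty}.
\end{equation}
It remains to estimate $\|f\|_{L^\infty}$.

\subsection{Derivatives of the matrix coefficients}
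In general the $\mu$-derivatives of $\Phi_{\mu,\xi}(v,x)$ grow with $v$ and $x$.
The main point of the proof is that there is no such growth in the directions
which annihilate $v$.

\begin{lemma}\label{key}
Let $v\in\fv$. Let $\delta\in\Herm(n)$ satisfy $\|\delta\|\leq1$ and
$\delta v_l=0$ for all $l$. Then, for $\mu\in\cO$, $x\in\R$ and $j\geq0$,
\[
|\partial_\delta^j\Phi_{\mu,\xi}(v,x)|\leq C_jh^{-sj},
\]
where $\partial_\delta$ is the derivative with respect to $\mu$ in the direction
$\delta$. The constant does not depend on $v$, $x$ or $\delta$.
\end{lemma}

\begin{proof}
We work along the line $\mu+t\delta$, and denote $d/dt$ by a dot. Then
$\dot\sB v=0$. Put
\[
\sN=\dot\sT\sT^{-1},\qquad \sH=\frac1{2i}(\sN\sJ-\sJ\sN^*).
\]
The matrix $\sH$ is Hermitian. Differentiating $\sT^*\sJ\sT=\sB$, and using
$\sB^{-1}=\sT^{-1}\sJ(\sT^*)^{-1}$, we obtain
$\sN+\sJ\sN^*\sJ=\sT\sB^{-1}\dot\sB\sT^{-1}$. Therefore
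\[
i\sH\sJ=\sN-\tfrac12\sT\sB^{-1}\dot\sB\sT^{-1}.
\]
The last term annihilates $\sT v$. It also commutes with
$\sM\sJ=\sT\sS\sT^{-1}$. Indeed, $\sB$ and $\dot\sB$ both satisfy
\eqref{hankel}, so $\sB^{-1}\dot\sB$ commutes with $\sS$. Consequently
\[
\frac{d}{dt}(\sT v)=i\sH\sJ\,\sT v,\qquad
\frac{d}{dt}(\sM\sJ)=[i\sH\sJ,\sM\sJ].
\]
Let $S(t)$ and $W(t)$ be associated with $\sH(t)$ as in Section \ref{sec2}. The
two equations give $\sT(t)v=S(t)\sT(0)v$ and $\sM(t)=S(t)\sM(0)S(t)^*$. By
\eqref{cov}, the unitary operator
\[
\Pi(t)=e^{i\sqrt{\lambda/2}\,(\sT(t)v)^w}e^{ix\sM(t)^w}
\]
equals $W(t)\Pi(0)W(t)^{-1}$. Hence
\[
\Phi_{\mu+t\delta,\xi}(v,x)=\la\Pi(0)W^{-1}\psi,W^{-1}\psi\ra .
\]
We have $\frac{d}{dt}W^{-1}\psi=W^{-1}\mathcal D\psi$, where
$\mathcal D=\partial_\delta-i\sH^w$. By Leibniz's rule, it suffices to show that
$h^s\mathcal D$ preserves admissible vectors.

This is clear for $h^s\partial_\delta$. As for $\sH^w$, \eqref{T} gives
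\[
\sN=\diag(\dot D_\alpha/D_\alpha)+\diag(D_\alpha)\,\dot\sR\sR^{-1}
\diag(D_\alpha^{-1}).
\]
So $\sN_{\alpha\alpha'}$ is $h^{-1}D_\alpha/D_{\alpha'}$ times a symbol. By
\eqref{symbols}, $h^mD_{\alpha'}^{-2}$ is a symbol. Thus $\sN_{\alpha\alpha'}$
is $h^{-m-1}D_\alpha D_{\alpha'}$ times a symbol, and so is
$\sH_{\alpha\alpha'}$. Since $s=m+1$, the operator $h^s\sH^w$ is a sum of
products of $D_\alpha Z_\alpha^*$ and $D_{\alpha'}Z_{\alpha'}$, with symbols as
coefficients. Such operators preserve admissibility.
\end{proof}

\subsection{The uniform estimate}
We claim that
\begin{equation}\label{sup}
\|f\|_{L^\infty}\lesssim V^{1/2}R^{-\Delta/2}.
\end{equation}
The right-hand side is bounded below by a power of $\lambda$. So it is enough,
at each point, to prove either this bound or the bound $O(\lambda^{-N})$ for all
$N$. Fix $g=\exp(v+z)\exp(xX)$. By \eqref{xloc} we may assume
$T/2\leq x\leq3T/2$.

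The matrices $v_0,\dots,v_{m-1}$ have $q$ columns in all. Choose a subspace
$\cY\subset\C^n$ of codimension $q$ which is orthogonal to all of them. There is
$y\in\Herm(n)$, depending on $z$, such that $\lambda\la\sB,z\ra-\tr(\mu y)$ is
independent of $\mu$. By \eqref{fmu}, it suffices to estimate, uniformly in
$\xi$, the integral
\begin{equation}\label{osc}
\int e^{i\tr(\mu y)-ix\Omega(\mu)}\,\varrho(\mu)e^{-ie/h}\Phi_{\mu,\xi}(v,x)\,
d\mu .
\end{equation}

\emph{Case 1: $\|(y-x\nabla\Omega(\mu_0))_\cY\|\leq R/4$ for some
$\mu_0\in\cO$.} The group $U(\cY)$ fixes $v$. By \eqref{equiv}, the factor which
multiplies $e^{i\tr(\mu y)}$ in \eqref{osc} is invariant under conjugation by
$U(\cY)$. This factor is supported in the unit ball, and it is bounded by a
multiple of $\varrho$. So its $L^2$ norm is $O(V^{1/2})$. Lemma \ref{strauss},
with $y^0=x\nabla\Omega(\mu_0)$, gives the bound in \eqref{sup}.

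\emph{Case 2: $\|(y-x\nabla\Omega(\mu))_\cY\|>R/4$ for all $\mu\in\cO$.} We
integrate by parts along the subspace of those $\delta\in\Herm(n)$ which vanish
on $\cY^\perp$. We use the rescaled variable $h^{-s}\mu$. In this variable, and
along this subspace, the following hold.
\begin{itemize}
\item The gradient of the phase $\tr(\mu y)-x\Omega(\mu)$ has size
$\gtrsim h^sR\asymp\lambda$.
\item By \eqref{Omega}, the derivatives of the phase of order $j\geq2$ are
$O(\lambda h^{(s-1)(j-1)})=O(\lambda)$.
\item All derivatives of the amplitude are bounded. For $\Phi$ this follows from
Lemma \ref{key} and polarization. For $\varrho\,e^{-ie/h}$, each
$\mu$-derivative costs $O(h^{-2})$, and $s\geq2$.
\end{itemize}
Each integration by parts therefore gains a factor $1/\lambda$. As $\cO$ has
bounded measure, \eqref{osc} is $O(\lambda^{-N})$ for every $N$. This proves
\eqref{sup}.

\subsection{Conclusion}
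From \eqref{dual}, \eqref{sup}, \eqref{R} and \eqref{V} we obtain
\[
\|K\|_{L^1}\gtrsim V^{1/2}R^{\Delta/2}\gtrsim
\lambda^{-n^2/2}\,h^{-(s\Delta-r^3)/2}.
\]
By \eqref{scale}, this means that
\[
\vs_1\geq\frac{\kappa(s\Delta-r^3)-n^2}{2(\kappa+2)}.
\]
The group does not depend on $\kappa$. Letting $\kappa\to\infty$ we get
\eqref{goal}.

The right-hand side of \eqref{goal} is $sr^4/2-O_s(r^3)$. By \eqref{dim}, the
dimension of $G_{s,r^2,r}$ is $d_r=r^4+2mr^3+m+1$. Given a large $d$, take the
largest $r$ with $d_r\leq d$, so that $d=r^4+O_s(r^3)$. Consider
$G_{s,r^2,r}\times\R^{d-d_r}$, with the sum of $L$ and the Euclidean Laplacian.
The representations $\pi$, extended trivially to the second factor, give the
same lower bound there. Hence
\[
\vs_1\geq\frac{sd}{2}-C_sd^{3/4}.
\]
For the finitely many remaining $d\geq s+1$, this holds on any group of step $s$
and dimension $d$ once $C_s$ is large enough. \qed

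\section{Negative results for $L^p$ and quadratic growth}\label{sec6}

The case of general $p$ in Theorem \ref{main} follows from the case $p=1$, the
inequality $Q\leq sd$, and the next statement.

\begin{proposition}
On every Carnot group, $\vs_p=\vs_{p'}$, and $\vs_p\geq\vs_1-Q(1-1/p)$ for
$1\leq p\leq2$.
\end{proposition}

\begin{proof}
The operator in \eqref{loss} equals its transpose, so $\vs_p=\vs_{p'}$. Let
$K_t$ be its kernel, and let $\varepsilon>0$. By Theorem \ref{calculus} (ii) and
the Cauchy--Schwarz inequality,
\[
\int_{|g|>t^{1+\varepsilon}}|K_t|\lesssim
t^{\nu+1}\,t^{-(1+\varepsilon)(\nu-Q/2)}\lesssim1
\]
if $\nu$ is large. Choose $\tilde\chi\in C_0^\infty((0,\infty))$ equal to one on
the support of $\chi$. Then $K_t$ is the image of the kernel of
$\tilde\chi(\sqrt L)$ under the operator in \eqref{loss}. So
$\|K_t\|_{L^p}\lesssim t^{\vs_p+\varepsilon}$. H\"older's inequality on the ball
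$|g|\leq t^{1+\varepsilon}$ gives
\[
\|K_t\|_{L^1}\lesssim1+t^{(1+\varepsilon)Q(1-1/p)+\vs_p+\varepsilon}.
\]
Now let $\varepsilon\to0$.
\end{proof}

\noindent{\bf Proof of Corollary \ref{cor}.} It suffices to show that each
statement implies $\vs_p\leq\nu+2$. Let $F_t(y)=e^{ity}\chi(y)$ and
$\tilde F_t(y)=F_t(\sqrt y)$, for $t\geq1$. Let $\tilde\chi$ be as above. For
(d) the claim is immediate, since $\|F_t\|_{C^\nu}\lesssim t^\nu$.

Assume (a). By homogeneity and Theorem \ref{calculus} (ii), the operator
$\cos(t'\sqrt L)\tilde\chi(\sqrt L)$ has norm $O((1+|t'|)^\nu)$ on $L^p$.
Fourier inversion for the even extension of $F_t$ gives $\vs_p\leq\nu$. In the
same way, (b) gives the bound $O((1+|t'|)^\nu)$ for
$e^{it'L}\tilde\chi(\sqrt L)$. Fourier inversion for $\tilde F_t$ then yields
$\|\tilde F_t(L)\|_{L^p\to L^p}\lesssim\|\tilde F_t\|_{H^{\nu+1}}\lesssim
t^{\nu+1}$.

Assume (c), and let $k=\lceil\nu\rceil$. The means $(1-L/y)_+^k$ are averages of
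means of order $\nu$, so they are uniformly bounded on $L^p$. The formula
\[
\tilde F_t(L)=\frac{(-1)^{k+1}}{k!}\int_0^\infty\tilde F_t^{(k+1)}(y)\,y^k\,
(1-L/y)_+^k\,dy
\]
gives $\vs_p\leq k+1\leq\nu+2$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{example}.} Consider $G_{m+1,1,1}$, which has
dimension $3m+1$. There is only one block $\beta$. In Section \ref{sec4} take
$\mu=2/\lambda$, so that $c_\beta=1/\lambda$, and take $\bI=0$. Then $\psi$ is a
combination of Hermite functions of bounded degree. Moreover $\|\sT\|\lesssim1$
and $\|\sT^{-1}\|\lesssim\lambda^{m/2}$.

By \eqref{inter}, the symplectic map of $e^{ix\sM^w}$ is
$\sT e^{ix\sS}\sT^{-1}$. Let $k=\lfloor m/2\rfloor$. The entries of $e^{ix\sS}$
are $(ix)^{l-l'}/(l-l')!$ for $l\geq l'$. Consider its minor with rows
$m-k\leq l<m$ and columns $0\leq l'<k$. It equals
\[
(ix)^{k(m-k)}\det\big(1/(l-l')!\big).
\]
This determinant is non-zero. Indeed, $l!/(l-l')!$ is a monic polynomial of
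degree $l'$ in $l$, so it reduces to a Vandermonde determinant.

Thus the product of the $k$ largest singular values of $\sT e^{ix\sS}\sT^{-1}$,
as a complex matrix, is $\gtrsim\lambda^{-mk/2}|x|^{k(m-k)}$. Each singular
value occurs twice for the underlying real map. Lemma \ref{disp} therefore gives
\[
|\Phi_{\mu,\xi}(v,x)|\lesssim\lambda^{mk/2}|x|^{-k(m-k)} .
\]
Use this in \eqref{fmu} for $|x-T|\leq T/2$, and use \eqref{xloc} elsewhere. We
get $\|f_\mu\|_{L^\infty}\lesssim\lambda^{mk/2}T^{-k(m-k)}$. By \eqref{pair},
\[
\|K\|_{L^1}\gtrsim\lambda^{-mk/2}\,\lambda^{(\kappa+1)k(m-k)} .
\]
Comparing with \eqref{scale} and letting $\kappa\to\infty$, we find
$\vs_1\geq k(m-k)=\lfloor m^2/4\rfloor$.

Products with $\R$ and $\R^2$ cover the other large dimensions, as in Section
\ref{sec5}. Conversely, every Carnot group satisfies
$\vs_1\leq Q/2\leq d^2/2$, by \eqref{known}. \qed

\end{document}
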